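\documentclass[10pt,reqno]{amsart}
\usepackage{enumerate}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title[Free convolution powers of noncommutative distributions]{Supports and regularity for free convolution powers of noncommutative distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be the joint distribution of any $k$ bounded selfadjoint elements of a tracial $W^*$-probability space, and let $p>1$. We prove that the law of every selfadjoint noncommutative polynomial $f$ under the free convolution power $\mu^{\boxplus p}$ has no singular continuous part, has finitely many atoms, and outside a finite set has a density which is locally H\"older continuous with the optimal exponent $1/3$. No freeness or regularity is assumed of $\mu$. If the covariance of $\mu$ is nonsingular, the same holds for $\mu^{\boxplus p}\boxplus\nu$ with $\nu$ arbitrary, and in particular for free Brownian motion with any initial distribution. If moreover $f$ is not composite, then outside an explicit finite set the density is analytic wherever it is positive. As applications, we obtain uniform convergence of densities in the multivariate free central limit theorem, and we show that Boolean convolution powers do not change the support of the absolutely continuous part.
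\end{abstract}

\maketitle

\section{Introduction}

For a probability measure $\mu$ on $\R$ and a real number $p\geq1$, let $\mu^{\boxplus p}$ be the free convolution power of Nica and Speicher \cite{NS}. However rough $\mu$ may be, this measure is regular as soon as $p>1$. Belinschi and Bercovici \cite{BB1,BB2} proved that it has finitely many atoms and no singular continuous part, and that its density is analytic where it is positive and finite. Huang described its support in \cite{H1}. He showed in \cite{H2} that the Boolean powers $(\mu^{\boxplus p})^{\uplus q}$ also have analytic densities, whose support does not depend on $q$. Related theorems are due to Biane \cite{Biane} for free Brownian motion and to Belinschi \cite{Bel} for $\mu\boxplus\nu$. H\"older estimates with exponent $1/3$ are found in \cite{Biane,BWZ}, and the uniform convergence of densities in the free central limit theorem was discovered by Bercovici and Voiculescu \cite{BV}.

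Free convolution and its powers are also defined on the set $\cT(k)$ of joint distributions of $k$-tuples $X=(X_1,\dots,X_k)$ of bounded selfadjoint elements in tracial $W^*$-probability spaces. Up to a dilation, $\mu^{\boxplus p}$ is the distribution of the compression of $X$ by a free projection of trace $1/p$ \cite{NS}. A joint distribution has no density, and its regularity is studied through the laws $f_*\mu$ of the selfadjoint polynomials $f(X)$. It is natural to ask whether the one-variable theory survives, that is, whether $f_*(\mu^{\boxplus p})$ is regular for all $\mu$, all $f$, and all $p>1$.

The results available for $k\geq2$ require much of the tuple. Absence of atoms is known for free nonatomic variables \cite{SS} and for tuples of maximal free entropy dimension \cite{CS,MSW}, and the atoms which can arise from free variables are studied in \cite{BBL,ACSY}. Charlesworth and Shlyakhtenko \cite{CS} obtained absolute continuity for monomials in variables with a dual system. Under finite free Fisher information, Banna and Mai \cite{BM} proved that the distribution function is H\"older continuous, with an exponent which decays exponentially in $\deg f$. For semicircular variables the Cauchy transform is algebraic \cite{SS}, and the Dyson equation gives finer information. This was done in \cite{AEK} under a flatness hypothesis which linearizations of polynomials do not satisfy in general, and in \cite{FKN} for quadratic polynomials. Algebraic conditions on a pencil or a polynomial take the place of flatness in the recent works \cite{Kar,CKMYZ,Bulk}, which concern semicircular or circular variables and their matrix models. None of these results gives a density for a general $\mu^{\boxplus p}$.

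In this paper we answer the question affirmatively. Call $\mu$ nondegenerate if $1,X_1,\dots,X_k$ are linearly independent. Our main result, Theorem \ref{main}, concerns the measures
\[f_*(\mu^{\boxplus p}\boxplus\nu),\qquad p>1,\]
where $\mu\in\cT(k)$ is nondegenerate and $\nu\in\cT(k)$ is arbitrary. For every nonconstant selfadjoint $f$, such a measure has finitely many atoms and no singular continuous part, and outside a finite set its density is locally H\"older continuous with exponent $1/3$. Every $f$ is a one-variable polynomial of a polynomial which is not composite. If $f$ itself is not composite, the finite set can be taken to consist of the points $\lambda$ at which $\lambda-f$ factors, together with the large atoms of $f(pX+Y)$, where $X$ and $Y$ are free with distributions $\mu$ and $\nu$. Off this set the density is analytic wherever it is positive. For $f_*(\mu^{\boxplus p})$, the statements on atoms, singular part, and H\"older continuity hold with no hypothesis on $\mu$. Taking $\mu$ semicircular extends Biane's regularity theorem to free Brownian motion started at an arbitrary tuple.

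The estimates are uniform under perturbations of $\mu$ and $\nu$. This yields uniform convergence of densities in the multivariate free central limit theorem. We also extend to $k$-tuples the theorem of \cite{H2} that the absolutely continuous part of a Boolean power has a support independent of $q$. For $q\neq1$ we do not determine the singular part, and we do not study how the number of components varies with $p$.

As in \cite{BMS}, we linearize $f$ and use matrix-valued subordination. The difficulty is that near the real axis the imaginary parts of the subordination functions may degenerate in some directions and not in others. We regard these functions as a pair of complementary subspaces, each of which is a barycenter, in the spirit of \cite{DE}. A degeneration then produces a subspace which violates a dimension inequality, similar to the stability condition for quiver representations \cite{King}. For $p>1$ this inequality follows from the irreducibility of $\lambda-f$, whatever relations the variables satisfy. The passage from a stability bound of order $\rho^{-2}$, where $\rho$ is the size of the density, to the exponent $1/3$ follows \cite{Biane,AEK}.

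Section 2 collects the facts that we need from algebra and free probability. Section 3 constructs irreducible linearizations. Section 4 sets up the subordination and proves the dimension inequality. Section 5 studies the boundary behavior of the subordination. Section 6 contains the main theorem and its consequences.

\section{Preliminary}

Let $\cR=\C\langle x_1,\dots,x_k\rangle$, with the involution which fixes each $x_j$. A nonconstant $f\in\cR$ is \emph{irreducible} if it is not a product of two nonconstant polynomials. It is \emph{composite} if $f=\varphi(h)$ for some $h\in\cR$ and some one-variable polynomial $\varphi$ of degree at least two. The three parts of the next theorem are due to Cohn \cite{Cohn}, Bergman \cite{Berg}, and Vol\v{c}i\v{c} \cite{Vol}, respectively.

\begin{thm}\label{alg}
Let $f\in\cR$ be nonconstant.
\begin{enumerate}[$\quad(1)$]
\item Every right ideal of $\cR$ is a free module, and $\cR$ embeds in a skew field.
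\item The centralizer of $f$ in $\cR$ equals $\C[h]$ for some $h\in\cR$.
\item If $f$ is not composite, then $\lambda-f$ is irreducible for all but finitely many $\lambda\in\C$.
\end{enumerate}
\end{thm}

The generator $h$ in (2) is not composite, since $h=\varphi(h_1)$ forces $h_1\in\C[h]$. If $f=f^*$, then $h^*$ is another generator, and hence an affine function of $h$. One of $h+h^*$ and $i(h-h^*)$ is then a selfadjoint generator. Thus every nonconstant selfadjoint $f$ has the form
\begin{equation}\label{comp}
f=\varphi(h),\qquad\text{with $\varphi$ real, and $h=h^*$ not composite.}
\end{equation}

Let $(M,\tau)$ be a von Neumann algebra with a faithful normal tracial state. We apply $\tau$ and conditional expectations entrywise to matrices over $M$, and we put $\|T\|_2^2=\Tr\tau(T^*T)$. Closed subspaces of $L^2(M)^n$ which are invariant under right multiplication by $M$ have a von Neumann dimension, normalized so that $\dim L^2(M)^n=n$. The rank $\rk T$ of a matrix is the dimension of the closure of its range. It depends only on the $*$-distribution of the entries. It is subadditive, does not increase under multiplication, and is lower semicontinuous in norm. The sum $\rk T+\dim\ker T$ is the number of columns of $T$. In particular, an injective square matrix has dense range, and a left invertible square matrix is invertible.

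If $X$ has distribution $\mu\in\cT(k)$, define
\[\delta(\mu)=\min\{\rk(c_0+c_1X_1+\dots+c_kX_k):0\neq c\in\C^{k+1}\}.\]
The minimum is attained, by semicontinuity on the unit sphere. Hence $\delta(\mu)>0$ if and only if $\mu$ is nondegenerate. For $k=1$, the number $1-\delta(\mu)$ is the largest mass of a point. We write $\mu_m\to\mu$ if all moments converge and the norms of the variables remain bounded.

The distribution $\mu^{\boxplus p}$ is defined by multiplying the free cumulants of $\mu$ by $p$. We use the following realization from \cite[Section 1]{NS}.

\begin{prop}\label{model}
Let $\mu,\nu\in\cT(k)$ and $p>1$. Let $\cA_1,\cA_2\subset M$ be free von Neumann subalgebras. Suppose that $\cA_1$ is generated by a tuple $X$ with distribution $\mu$. Suppose that $\cA_2$ is generated by a projection $P$ of trace $1/p$ and a tuple $Y=PYP$ which has distribution $\nu$ in $(PMP,p\tau)$. Then $Z=pPXP+Y$ has distribution $\mu^{\boxplus p}\boxplus\nu$ in $(PMP,p\tau)$.
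\end{prop}

We denote by $\mathbb{E}_j$ the trace-preserving conditional expectation onto $\cA_j$.

\begin{lem}\label{free}
Let $D_j\in M_N(\cA_j)$ satisfy $\tau(D_j)=0$, and let $D=\left(\begin{smallmatrix}0&D_2\\D_1&0\end{smallmatrix}\right)$. Suppose that $\tau(D^*D)\leq\theta\leq1$.
\begin{enumerate}[$\quad(1)$]
\item The powers $D^m$, $m\geq0$, are mutually orthogonal, $\|D^m\|_2^2\leq2N\theta^m$, and $\mathbb{E}_j(D^m)=0$ for $m\geq2$.
\item The operator $1+D$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
The entries of $D^m$ are sums of alternating words of length $m$ in centered elements. By freeness, words of different lengths are orthogonal, and words of length at least two are orthogonal to $\cA_1$ and $\cA_2$. Words of a given type span the Hilbert space tensor product of the corresponding centered spaces. Hence
\[\tau((D^m)^*D^m)=\tau\big(D^*\,\tau((D^{m-1})^*D^{m-1})\,D\big)\leq\theta^m,\]
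which proves (1). If $K$ is the projection onto $\ker(1+D)$, then $D^mK=(-1)^mK$, so $|\Tr\tau(KD^m)|=\Tr\tau(K)$ for every $m$. Bessel's inequality forces $K=0$.
\end{proof}

\section{Irreducible linearizations}

By a \emph{pencil} we mean an expression
\[L(z,x)=A(z)-a(x),\qquad A(z)=A_0+zA_1,\qquad a(x)=a_1x_1+\dots+a_kx_k,\]
with Hermitian $N\times N$ coefficients, where $A_1\geq0$, $A_1\neq0$, and some $a_j\neq0$. We also require that $L(z,Z)$ be invertible for every $z\notin\R$ and every tuple $Z$ of bounded selfadjoint operators. This is automatic if $A_1=1$.

The pencil is \emph{irreducible at} $\lambda\in\R$ if the only subspaces $U,U'\subset\C^N$ satisfying
\begin{equation}\label{irr}
A(\lambda)U\subset U',\qquad a_jU\subset U'\quad(1\leq j\leq k),\qquad\dim U\geq\dim U'
\end{equation}
are $U=U'=0$ and $U=U'=\C^N$. In this case $\bigcap_j\ker a_j=0$. Indeed, a nonzero vector $u$ in this intersection would give the pair $U=\C u$, $U'=\C A(\lambda)u$, whence $N=1$ and all $a_j=0$.

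Minimal linearizations are discussed in \cite{EKN}, and their relation to factorization in \cite{HKV}. We prove the version that we need. Let $\e$ be the first basis vector of $\C^N$.

\begin{prop}\label{lin}
For every nonconstant selfadjoint $f\in\cR$ there is a pencil $L$ with $A_1=\e\e^*$ which has the following properties.
\begin{enumerate}[$\quad(1)$]
\item For $z\notin\R$ we have $\e^*L(z,Z)^{-1}\e=(z-f(Z))^{-1}$. For $\lambda\in\R$ and $Z$ in a tracial $W^*$-probability space, $\dim\ker L(\lambda,Z)=\dim\ker(\lambda-f(Z))$.
\item If $\lambda\in\R$ and $\lambda-f$ is irreducible, then $L$ is irreducible at $\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Define a Hermitian form on the span of the nonempty words, by letting $\langle v,w\rangle$ be the coefficient of $v^*w$ in $f$. Left multiplication by $x_j$ is symmetric for this form, and words of length at least $\deg f$ lie in its null space. Identify the quotient by the null space with $\C^{N-1}$. Let $B$ be the invertible matrix of the induced form, $T_j$ the operator induced by $x_j$, and $[w]$ the class of $w$. The matrices $BT_j$ are Hermitian, and $T(x)=\sum T_jx_j$ is nilpotent. Put
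\[\xi(x)=\sum_j[x_j]\,x_j,\qquad b(x)=(1-T(x))^{-1}\xi(x)=\sum_w[w]\,w.\]
If $\ell$ is the affine part of $f$, then $\xi^*Bb=f-\ell$. Define
\[L(z,x)=\begin{pmatrix}z-\ell(x)&-\xi(x)^*B\\-B\xi(x)&B(1-T(x))\end{pmatrix},\qquad\Psi=\begin{pmatrix}1&0\\b&1\end{pmatrix},\qquad u=\Psi\e.\]
Then $Lu=(z-f)\e$, $u^*L=(z-f)\e^*$, and
\begin{equation}\label{schur}
\Psi^*L\Psi=\diag\big(z-f,\;B(1-T(x))\big).
\end{equation}
Both $\Psi$ and the second block are invertible over $\cR$, so $L$ is a pencil and (1) holds. Since the classes $[w]$ span $\C^{N-1}$, the entries of $u$ are linearly independent over $\C$. Their degrees are less than $\deg f$.

Now put $z=\lambda$ and suppose that $f_0=\lambda-f$ is irreducible. We claim that if $L=L'L''$ with $L',L''\in M_N(\cR)$, then one of the factors is invertible over $\cR$. By \eqref{schur} and Theorem \ref{alg}(1), the three matrices are invertible over a skew field, so they are injective on $\cR^N$. Also $\Psi^*L\cR^N=f_0\cR\oplus\cR^{N-1}$. The larger module $\Psi^*L'\cR^N$ therefore equals $I\oplus\cR^{N-1}$, for a right ideal $I$ containing $f_0$. This module is free of rank $N$, so the free module $I$ has rank one. Write $I=h_1\cR$ and $f_0=h_1h_2$. If $h_1$ is constant, then $L'$ is onto. If $h_2$ is constant, then $L'\cR^N=L\cR^N$ and $L''$ is onto. This proves the claim.

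Let $U,U'$ satisfy \eqref{irr}. Since $L$ is injective over the skew field, they have the same dimension $m$. Suppose that $0<m<N$. After constant changes of bases for the rows and the columns, we have
\[L=\begin{pmatrix}L_1&L_3\\0&L_2\end{pmatrix}=\begin{pmatrix}1&0\\0&L_2\end{pmatrix}\begin{pmatrix}L_1&L_3\\0&1\end{pmatrix},\qquad L_1\in M_m(\cR).\]
By the claim, $L_1$ or $L_2$ is invertible over $\cR$. If $L_2$ is invertible, the last rows of $Lu=f_0\e$ show that a nontrivial linear combination of the entries of $u$ lies in $\cR f_0$. If $L_1$ is invertible, the first columns of $u^*L=f_0\e^*$ show that a nontrivial linear combination of the entries of $u^*$ lies in $f_0\cR$. Both are impossible, because these combinations are nonzero and have degree less than $\deg f_0$.
\end{proof}

\section{Subordination for $\mu^{\boxplus p}\boxplus\nu$}

Fix a pencil $L$, a number $p>1$, and $\mu,\nu\in\cT(k)$. We use the notation of Proposition \ref{model}, and we note that $P$ is central in $\cA_2$. The function to be studied is
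\[G(z)=p\tau\big(L(z,Z)^{-1}\big)\in M_N(\C),\qquad z\in\C^+,\]
where the inverse is taken in $M_N(PMP)$.

Let $V=\C^N\oplus\C^N$, $J=\left(\begin{smallmatrix}0&-i\\i&0\end{smallmatrix}\right)$, and $[v,v']=v'^*Jv$. We extend this form to $V\otimes L^2(M)$ by means of $\tau$. For a subspace $V'\subset V$, we also write $V'$ for $V'\otimes L^2(M)$. Let $V^\pm$ be the eigenspaces of $J$, and call a subspace of $V$ of dimension $N$ a \emph{plane}. The nonnegative planes are the graphs of the contractions $V^+\to V^-$, and the nonpositive planes are the graphs of the contractions $V^-\to V^+$. A plane is definite exactly when its contraction has norm less than one.

Consider the $2N\times N$ matrices
\[F_1(z)=F_1=\begin{pmatrix}1\\p\,a(X)\end{pmatrix},\qquad F_2(z)=\begin{pmatrix}P\\A(z)P-a(Y)+1-P\end{pmatrix},\]
which have entries in $\cA_1$ and $\cA_2$, respectively. They satisfy $F_j^*F_j\geq1$ and
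\begin{equation}\label{frames}
F_j(\bar z)^*JF_j(z)=0,\qquad F_2(z)^*JF_2(z)=2(\Im z)A_1P.
\end{equation}
Let $\Lambda_j=\Lambda_j(z)$ be the range of $F_j(z)$. By a count of dimensions, it is also the kernel of $F_j(\bar z)^*J$. For $\Im z\geq0$, the $V^-$-block of $F_1$ and the $V^+$-block of $F_2(z)$ are bounded below, and hence invertible. Thus $\Lambda_1$ is the graph of a contraction from $V^-$ to $V^+$ with entries in $\cA_1$, and $\Lambda_2$ is the graph of a contraction from $V^+$ to $V^-$ with entries in $\cA_2$. We will use the fact that graphs of contractions in opposite directions are complementary whenever one of the contractions has norm less than one.

With respect to $P$ and $1-P$, the matrix $F_2(\bar z)^*JF_1$ is triangular, with diagonal entries $iL(z,Z)$ and $i$. For $z\in\C^+$, the idempotent
\begin{equation}\label{Pi}
\Pi(z)=F_1\big(F_2(\bar z)^*JF_1\big)^{-1}F_2(\bar z)^*J
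\end{equation}
is therefore defined and analytic in $z$. Its range is $\Lambda_1$, its kernel is $\Lambda_2$, and its upper right block is $-L(z,Z)^{-1}$. Put
\[Q(z)=\tau(\Pi(z)),\qquad H(z)=J-JQ(z)-Q(z)^*J,\qquad\rho(z)=\|H(z)\|.\]
In terms of $N\times N$ blocks,
\begin{equation}\label{blocks}
Q_{12}=-\frac1pG,\qquad H_{22}=-\frac2p\Im G.
\end{equation}
Since $-\Im G=p(\Im z)\tau(L^{-1}A_1(L^{-1})^*)\neq0$, we have $\rho>0$ on $\C^+$.

We also need a regularization. For $0\leq\varepsilon<1$, put $\Lambda_1^\varepsilon=(1-\varepsilon J)\Lambda_1$ and $\Lambda_2^\varepsilon=(1+\varepsilon J)\Lambda_2$. This multiplies the two contractions by $(1-\varepsilon)/(1+\varepsilon)$. Let $\Pi^\varepsilon$ be the idempotent with range $\Lambda_1^\varepsilon$ and kernel $\Lambda_2^\varepsilon$, and define $Q^\varepsilon$ and $H^\varepsilon$ from it as above. The analog of \eqref{Pi} shows that $\Pi^\varepsilon(z)\to\Pi(z)$ in norm as $\varepsilon\to0$, for each $z\in\C^+$.

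A decomposition $V=S\oplus W$ into planes is \emph{centered} for $(\Lambda_1,\Lambda_2)$ if $\Lambda_1$ is the graph of some $D_1\in\mathrm{Hom}(S,W)\otimes\cA_1$, if $\Lambda_2$ is the graph of some $D_2\in\mathrm{Hom}(W,S)\otimes\cA_2$, and if $\tau(D_1)=\tau(D_2)=0$. We then extend $D_1$ and $D_2$ by zero on $W$ and $S$, respectively, and write $D=D_1+D_2$. The next proposition is a form of matrix-valued subordination which is independent of coordinates; compare \cite{BMS}. The series in its proof is a familiar device, used for instance in \cite{Leh}.

\begin{prop}\label{sub}
Let $z\in\C^+$ and $0\leq\varepsilon<1$. The matrix $Q^\varepsilon(z)$ is idempotent. Its range $S$ is a nonpositive plane, its kernel $W$ is a nonnegative plane, and $V=S\oplus W$ is centered for $(\Lambda_1^\varepsilon,\Lambda_2^\varepsilon)$. Moreover,
\begin{equation}\label{flux}
(s+w)^*H^\varepsilon(s+w)=[w,w]-[s,s],\qquad s\in S,\ w\in W,
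\end{equation}
and $\tau(D^*H^\varepsilon D)\leq H^\varepsilon$. If $\varepsilon>0$, then $H^\varepsilon$ is positive definite.
\end{prop}

\begin{proof}
First let $\varepsilon>0$. There is $c\in(0,1)$ such that $[v,v]\leq-c\|v\|_2^2$ on $\Lambda_1^\varepsilon$ and $[v,v]\geq c\|v\|_2^2$ on $\Lambda_2^\varepsilon$. Given a nonnegative plane $W$, let $\Pi_W$ be the idempotent with range $\Lambda_1^\varepsilon$ and kernel $W$. Its entries lie in $\cA_1$. Since $\Pi_W$ vanishes on $W$ and $1-\Pi_W$ takes values in $W$, the matrix $\tau(\Pi_W)$ is an idempotent with kernel $W$. Call its range $S(W)$. For $s\in S(W)$ we have $\Pi_Ws=s+D_1s$, where $D_1s\in W\otimes\cA_1$ has mean zero. Hence
\begin{equation}\label{strict}
[s,s]+[D_1s,D_1s]=[\Pi_Ws,\Pi_Ws]\leq-c\|s\|^2,
\end{equation}
so $S(W)$ is negative definite. In the same way, $\Lambda_2^\varepsilon$ associates a positive definite plane $W(S)$ to each nonpositive plane $S$. The map $W\mapsto W(S(W))$ is continuous on a closed ball of matrices. By Brouwer's theorem it has a fixed point, and this gives a centered decomposition $V=S\oplus W$ into definite planes.

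Let $Q_0$ be the idempotent with range $S$ and kernel $W$, and let $H_0=J-JQ_0-Q_0^*J$. Then $H_0$ satisfies \eqref{flux}, so it is positive definite and makes $S$ and $W$ orthogonal. By \eqref{strict} and its analog for $D_2$, we have $\tau(D^*H_0D)\leq(1-c)H_0$. The operator $1+D$ maps $S$ onto $\Lambda_1^\varepsilon$ and $W$ onto $\Lambda_2^\varepsilon$. It is therefore invertible, and
\begin{equation}\label{conj}
\Pi^\varepsilon(1+D)=(1+D)Q_0.
\end{equation}
Lemma \ref{free}(1), applied in $H_0$-orthonormal bases of $S$ and $W$, gives $(1+D)^{-1}=\sum_{m\geq0}(-D)^m$ in $\|\cdot\|_2$. Using $DQ_0=(1-Q_0)D$, we obtain
\[\Pi^\varepsilon=Q_0+(2Q_0-1)\sum_{m\geq1}(-D)^m.\]
Thus $Q^\varepsilon=Q_0$, $\mathbb{E}_1\Pi^\varepsilon=Q_0+D_1$, and $\mathbb{E}_2\Pi^\varepsilon=Q_0-D_2$. This proves the proposition for $\varepsilon>0$.

The last three formulas show that $Q^\varepsilon$, $D_1$, and $D_2$ converge in norm as $\varepsilon\to0$. All the identities and non-strict inequalities pass to the limit. In particular, \eqref{conj} shows that the graph of the limiting $D_j$ is contained in $\Lambda_j$. Both spaces have dimension $N$, so they are equal.
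\end{proof}

We now come to the dimension inequality. This is the only place where the special form of $F_1$ and $F_2$ is used in an essential way. Let $X'$ and $Y'$ be free tuples with distributions $\mu$ and $\nu$, and put
\[\kappa(\lambda)=\dim\ker L(\lambda,pX'+Y').\]

\begin{prop}\label{stable}
Suppose that $L$ is irreducible at $\lambda$ and that $\kappa(\lambda)<(p-1)\delta(\mu)$. Then every subspace $V'$ of $V$ other than $0$ and $V$ satisfies
\begin{equation}\label{stab}
\dim(\Lambda_1\cap V')+\dim(\Lambda_2(\lambda)\cap V')<\dim V'.
\end{equation}
\end{prop}

\begin{proof}
Let $U$ be the projection of $V'$ to the first summand of $V$, and let $U'=\{y:(0,y)\in V'\}$. Write $d=\dim U$ and $d'=\dim U'$, so that $\dim V'=d+d'$. There is a linear map $b:U\to\C^N/U'$ such that
\[V'=\{(u,y):u\in U,\ y+U'=bu\}.\]
A tilde will denote the map $U\to\C^N/U'$ induced by an $N\times N$ matrix. Put
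\[n_1=\rk\big(p\,\tilde a(X')-b\big),\qquad n_2=\rk\big(\tilde A(\lambda)-\tilde a(Y')-b\big).\]
Then $\dim(\Lambda_1\cap V')=d-n_1$. Splitting $F_2$ by the central projection $P$, we get
\[\dim(\Lambda_2(\lambda)\cap V')=\frac1p(d-n_2)+\Big(1-\frac1p\Big)d'.\]
Thus \eqref{stab} is equivalent to
\begin{equation}\label{defect}
(p-1)n_1+(n_1+n_2-d+d')>0.
\end{equation}
By subadditivity, $n_1+n_2\geq\rk\tilde L$, where $\tilde L=\tilde A(\lambda)-\tilde a(pX'+Y')$.

Suppose first that some $\tilde a_j\neq0$. Then an entry of $p\,\tilde a(X')-b$ is a nontrivial linear combination of $1,X_1',\dots,X_k'$, so $n_1\geq\delta(\mu)$. The operator $L(\lambda,pX'+Y')$ maps $\ker\tilde L$ into $U'$, so $\dim\ker\tilde L\leq d'+\kappa(\lambda)$. The left side of \eqref{defect} is therefore at least $(p-1)\delta(\mu)-\kappa(\lambda)$, which is positive.

Suppose next that all $\tilde a_j=0$, and let $U_0=\ker\tilde A(\lambda)\subset U$. Then $\rk\tilde L=d-\dim U_0$, so the left side of \eqref{defect} is at least $d'-\dim U_0$. If this number is not positive, then the pair $U_0,U'$ satisfies \eqref{irr}. If $U_0=U'=\C^N$, then $V'=V$. If $U_0=U'=0$, then $U\subset\bigcap_j\ker a_j=0$ and $V'=0$. Both cases were excluded.
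\end{proof}

\section{Boundary behavior of the subordination}

Throughout this section, $L$, $p$, $\mu$, $\nu$, and $\lambda$ satisfy the hypotheses of Proposition \ref{stable}. Fix a bound $R$ for the norms of the variables. Among the pairs of distributions which obey this bound, let $\mathcal U$ be a neighborhood of $(\mu,\nu)$ for the convergence of moments. Let $\Delta=\{z\in\C^+:|z-\lambda|<r\}$. We will shrink $\mathcal U$ and $r$ finitely many times. The constructions of Section 4 apply to every pair in $\mathcal U$. The positive constants $c$, and the constants implied by $\lesssim$, are independent of that pair and of $z\in\Delta$.

The first lemma says that $H$ can become small only in all directions at the same rate.

\begin{lem}\label{key}
If $\mathcal U$ and $\Delta$ are small enough, then $H(z)\geq c\rho(z)$ for $z\in\Delta$.
\end{lem}

\begin{proof}
Suppose not. Then there are $(\mu_m,\nu_m)\to(\mu,\nu)$, $z_m\to\lambda$, and $\varepsilon_m\downarrow0$ such that the condition numbers of the corresponding positive definite matrices $H_m=H^{\varepsilon_m}(z_m)$ tend to infinity. Choose $g_m:\C^N\oplus\C^N\to V$ which maps the two summands onto the planes $S$ and $W$ of Proposition \ref{sub}, in such a way that $g_m^*H_mg_m$ is a scalar and $\|g_m\|=1$. Along a subsequence, $g_m$ converges to a nonzero singular matrix $g$. Let $V'$ be the range of $g$. We will contradict \eqref{stab}.

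In the coordinates given by $g_m$, the graph operators are $N\times N$ matrices $D_{1,m},D_{2,m}$ with $\tau(D_{j,m})=0$ and $\tau(D_{j,m}^*D_{j,m})\leq1$. Pass to a further subsequence along which $\tau(hD_{j,m})$ converges for every polynomial $h$ in the generators of the $j$-th algebra. By the Cauchy--Schwarz inequality and the convergence of moments, these limits equal $\tau(hD_j)$ for some $D_j\in M_N(L^2(\cA_j))$. Here $\cA_1$ and $\cA_2$ are the algebras which belong to $(\mu,\nu)$. We have $\tau(D_j)=0$ and $\tau(D_j^*D_j)\leq1$. The entries of $F_j$ are polynomials in the generators, so the equations which describe the graphs pass to the limit:
\begin{equation}\label{limit}
F_1^*Jg\begin{pmatrix}1\\D_1\end{pmatrix}=0,\qquad F_2(\lambda)^*Jg\begin{pmatrix}D_2\\1\end{pmatrix}=0.
\end{equation}

The matrices $D_j$ may be unbounded, so we truncate them. Given $\gamma>0$, choose projections $e_j\in\cA_j$ such that $\tau(1-e_j)<\gamma$ and $D_je_j$ is bounded. A spectral projection of the sum of $d^*d$ over the entries $d$ of $D_j$ will do. Put
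\[\hat D_j=D_je_j+b_j(1-e_j),\qquad b_j=\frac{\tau(D_j(1-e_j))}{\tau(1-e_j)},\]
with $b_j=0$ if $e_j=1$. Then $\tau(\hat D_j)=0$. Traciality and the Cauchy--Schwarz inequality give
\[\tau(\hat D_j^*\hat D_j)=\tau(e_jD_j^*D_je_j)+\tau(1-e_j)b_j^*b_j\leq\tau(D_j^*D_j)\leq1.\]
By Lemma \ref{free}(2), the matrix $\left(\begin{smallmatrix}1&\hat D_2\\\hat D_1&1\end{smallmatrix}\right)$ has dense range. Its product with $g$ therefore has rank $\dim V'$, and so
\[\dim V'\leq\rk\Big(g\begin{pmatrix}1\\\hat D_1\end{pmatrix}\Big)+\rk\Big(g\begin{pmatrix}\hat D_2\\1\end{pmatrix}\Big).\]
After multiplication on the right by $e_1$ and $e_2$, respectively, these two matrices take values in $\Lambda_1\cap V'$ and $\Lambda_2(\lambda)\cap V'$, by \eqref{limit}. Each multiplication lowers the rank by at most $N\gamma$. Hence
\[\dim V'\leq\dim(\Lambda_1\cap V')+\dim(\Lambda_2(\lambda)\cap V')+2N\gamma.\]
For small $\gamma$ this contradicts \eqref{stab}.
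\end{proof}

For $z\in\Delta$, choose $g=g(z)$ which maps the two summands of $\C^N\oplus\C^N$ onto $S$ and $W$, with $g^*Hg=\rho$. Lemma \ref{key} shows that
\[\|g\|\lesssim1,\qquad\|g^{-1}\|\lesssim1,\qquad\|Q\|\lesssim1,\qquad\rho\lesssim1.\]
From now on we write $D$ in these coordinates. Thus $D=\left(\begin{smallmatrix}0&D_2\\D_1&0\end{smallmatrix}\right)$ and $\tau(D^*D)\leq1$. We have no bound on the operator norm of $D$, and we will not need one.

\begin{lem}\label{rigid}
If $\mathcal U$ and $\Delta$ are small enough, then every $\Xi\in\mathrm{End}(V)$ satisfies
\[\min_{\zeta\in\C}\|\Xi-\zeta\|\lesssim\sum_{j=1}^2\|F_j(\bar z)^*J\,\Xi\,F_j(z)\|_2,\qquad z\in\Delta.\]
\end{lem}

\begin{proof}
By \eqref{frames}, the right side is a seminorm on $\mathrm{End}(V)/\C$. It depends continuously on $z$ and on the moments. It is therefore enough to show that it is a norm at $(\mu,\nu)$ and $z=\lambda$. If it vanishes at $\Xi$, then $\Xi\Lambda_j\subset\Lambda_j$ for $j=1,2$. After subtracting an eigenvalue, we may assume that $\Xi$ is singular. If $\Xi\neq0$, then its kernel $V'$ and its range $V''$ both satisfy \eqref{stab}. But $\dim(\Lambda_j\cap V')+\dim(\Lambda_j\cap V'')\geq N$ for each $j$, while $\dim V'+\dim V''=2N$. This is a contradiction.
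\end{proof}

On the space of scalar matrices of the form $\Gamma=\left(\begin{smallmatrix}0&\alpha\\\beta&0\end{smallmatrix}\right)$, define the linear operator
\[\cJ\Gamma=\Gamma-\tau(D\Gamma D).\]

\begin{lem}\label{jac}
There is $c_0>0$ such that $\|\cJ\Gamma\|_2\geq c\rho(z)^2\|\Gamma\|_2$ whenever $z\in\Delta$ and $\Im z\leq c_0\rho(z)$.
\end{lem}

\begin{proof}
Assume that $\|\Gamma\|_2=1$, and put $\sigma=\|D\Gamma-\Gamma D^*\|_2$. Since $\tau(D^*D)\leq1$, both $D\Gamma$ and $\Gamma D^*$ have $\|\cdot\|_2$-norm at most one. By traciality, their inner product is $\Tr(\Gamma^*\tau(D\Gamma D))$. Hence
\begin{equation}\label{sigma}
\sigma^2\leq2\Re\Tr(\Gamma^*\cJ\Gamma)\leq2\|\cJ\Gamma\|_2.
\end{equation}

Put $\Omega=g^*Jg$, $E=\diag(1,-1)$, and $\hat F_j=g^{-1}F_j$. By \eqref{flux}, the block diagonal part of $\Omega$ is $-\rho E$. The range of $\hat F_j(z)$ is the graph of $D_j$, and $\hat F_j(z)^*\Omega\hat F_j(\bar z)=0$ by \eqref{frames}. It follows that
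\[\Omega\hat F_1=\begin{pmatrix}-D_1^*y_1\\y_1\end{pmatrix},\qquad\Omega\hat F_2(\bar z)=\begin{pmatrix}y_2\\-D_2^*y_2\end{pmatrix},\]
where $\|y_j\|\lesssim1$ because the left sides are uniformly bounded. Therefore
\begin{align*}
E\Gamma\Omega\hat F_1&=\begin{pmatrix}1\\D_1\end{pmatrix}\alpha y_1+\begin{pmatrix}0\\(\beta D_1^*-D_1\alpha)y_1\end{pmatrix},\\
E\Gamma\Omega\hat F_2(\bar z)&=-\begin{pmatrix}D_2\\1\end{pmatrix}\beta y_2+\begin{pmatrix}(D_2\beta-\alpha D_2^*)y_2\\0\end{pmatrix}.
\end{align*}
In each line, the first term takes values in the graph of $D_j$, and the second term has $\|\cdot\|_2$-norm $\lesssim\sigma$. Thus $\Xi=gE\Gamma\Omega g^{-1}$ satisfies
\[\|F_j(\bar z)^*J\,\Xi\,F_j(\bar z)\|_2\lesssim\sigma,\qquad j=1,2.\]
Since $\|\Xi\|\lesssim1$ and $\|F_j(z)-F_j(\bar z)\|\lesssim\Im z$, Lemma \ref{rigid} shows that the distance from $E\Gamma\Omega$ to the scalars is $\lesssim\sigma+\Im z$. On the other hand, the off-diagonal part of $E\Gamma\Omega$ is $E\Gamma(-\rho E)=\rho\Gamma$. Hence $\rho\lesssim\sigma+\Im z$. If $c_0$ is small, we get $\rho\lesssim\sigma$, and \eqref{sigma} finishes the proof.
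\end{proof}

We can now describe $G$ near $\lambda$. With $A_1=1$, the following theorem is a regularity result for matrix-valued linear functions of $Z$, and it requires no flatness.

\begin{thm}\label{pencil}
Suppose that $L$ is irreducible at $\lambda$ and that $\kappa(\lambda)<(p-1)\delta(\mu)$. If $\mathcal U$ and $\Delta$ are small enough, then the following statements hold for every pair in $\mathcal U$.
\begin{enumerate}[$\quad(1)$]
\item The function $G$ extends continuously to $\overline\Delta$, and $\|G(z)-G(z')\|\lesssim|z-z'|^{1/3}$ there.
\item At each $x\in(\lambda-r,\lambda+r)$, either $\Im G(x)=0$ or $\Im G(x)$ is negative definite. In the second case, $G$ extends analytically to a neighborhood of $x$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $z_0\in\Delta$ and use the coordinates $g(z_0)$. For $z$ near $z_0$, the spaces $\Lambda_1$ and $\Lambda_2(z)$ are still graphs over the two summands. Let $D^z$ be the corresponding off-diagonal matrix, which is analytic in $z$. Every decomposition of $V$ close to the one at $z_0$ is its image under $1+\Gamma$, for a unique small off-diagonal $\Gamma$. We have $(1+\Gamma)^{-1}=(1-\Gamma^2)^{-1}(1-\Gamma)$, and the first factor is a block diagonal scalar matrix. The factor $1-\Gamma$ carries the graphs given by $D^z$ to those given by $(D^z-\Gamma)(1-\Gamma D^z)^{-1}$. Hence the new decomposition is centered for $(\Lambda_1,\Lambda_2(z))$ if and only if
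\begin{equation}\label{bary}
\Phi(z,\Gamma):=\tau\big((D^z-\Gamma)(1-\Gamma D^z)^{-1}\big)=0.
\end{equation}
The derivative of $\Phi$ in $\Gamma$ at $(z_0,0)$ is $-\cJ$. Let $\Gamma(z)$ describe the decomposition given by $Q(z)$. Differentiating \eqref{bary} at $z_0$ gives
\[\cJ\Gamma'(z_0)=\tau(\partial_zD^z).\]

We claim that the right side is uniformly bounded. Only $D_2^z$ depends on $z$. Write $\hat F_2(z)=\binom{D_2^z}{1}T(z)$, where $T(z)$ is invertible. At $z_0$ we then have
\[\partial_zD_2^z=\begin{pmatrix}1&-D_2\end{pmatrix}(\partial_z\hat F_2)\,T^{-1},\qquad T^{-1}=(\hat F_2^*\hat F_2)^{-1}\hat F_2^*\begin{pmatrix}D_2\\1\end{pmatrix}.\]
The Cauchy--Schwarz inequality yields $\|\tau(\partial_zD_2^z)\|\lesssim(1+\|D_2\|_2)^2\lesssim1$, as claimed. Since $\|Q'(z_0)\|\lesssim\|\Gamma'(z_0)\|$, Lemma \ref{jac} now gives
\begin{equation}\label{first}
\|Q'(z)\|\lesssim\rho(z)^{-2}\qquad\text{if }z\in\Delta\text{ and }\Im z\leq c_0\rho(z).
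\end{equation}

For each $v\in V$, the analytic function $v^*Jv-2v^*JQ(z)v$ has real part $v^*H(z)v\geq0$ on $\C^+$. By the Schwarz--Pick lemma and polarization,
\begin{equation}\label{second}
\|Q'(z)\|\lesssim\rho(z)/\Im z.
\end{equation}
If $\Im z>c_0\rho(z)$, this gives $\|Q'(z)\|\lesssim1$. Otherwise we take the geometric mean of \eqref{first} and \eqref{second} with weights $1/3$ and $2/3$. In both cases
\[\|Q'(z)\|\lesssim(\Im z)^{-2/3},\qquad z\in\Delta.\]
Shrink $\Delta$, and integrate along the path which goes up from $z$ by $|z-z'|$, then across, and then down to $z'$. We obtain $\|Q(z)-Q(z')\|\lesssim|z-z'|^{1/3}$. By \eqref{blocks}, this proves (1).

The inequalities $c\rho\leq H\leq\rho$ extend to $\overline\Delta$ by continuity. By \eqref{blocks}, $\Im G(x)$ vanishes if $\rho(x)=0$, and it is negative definite if $\rho(x)>0$. Suppose that $\rho(x)>0$. Then the range and the kernel of $Q(x)$ are definite planes, by \eqref{flux}. They are therefore complementary to $\Lambda_2(x)$ and $\Lambda_1$, respectively. So the graph operators are bounded at $x$. If $g(z)$ is chosen continuously near $x$, they are the norm limits of the graph operators at $z$ as $z\to x$. It follows that the decomposition at $x$ is centered, and that Lemma \ref{jac} holds at $x$. The function $\Phi$ formed with $z_0=x$ is thus analytic near $(x,0)$, vanishes there, and has an invertible derivative in $\Gamma$. By the implicit function theorem, \eqref{bary} has a unique small solution $\Gamma(z)$ for $z$ near $x$, and this solution is analytic. Since $Q$ is continuous, this solution describes $Q(z)$ when $z\in\C^+$ is near $x$. Hence $Q$ and $G$ extend analytically across $x$.
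\end{proof}

\section{Support and regularity for the measures $f_*(\mu^{\boxplus p}\boxplus\nu)$}

Let $\mu,\nu\in\cT(k)$ with $\mu$ nondegenerate, let $p>1$, and let $f\in\cR$ be selfadjoint and nonconstant. As before, $X'$ and $Y'$ are free tuples with distributions $\mu$ and $\nu$. Denote by $\Sigma$ the set of $\lambda\in\R$ for which at least one of the following holds:
\begin{enumerate}[$\quad(a)$]
\item the polynomial $\lambda-f$ is not irreducible;
\item the law of $f(pX'+Y')$ has an atom of mass at least $(p-1)\delta(\mu)$ at $\lambda$.
\end{enumerate}
Only finitely many points satisfy $(b)$, and none do if $p>1+1/\delta(\mu)$. No point satisfies $(a)$ if the homogeneous part of $f$ of top degree is irreducible. This is the case for $x_1x_2+x_2x_1$, for $i(x_1x_2-x_2x_1)$, and for $x_1^d+x_2^d$.

The following is our main theorem.

\begin{thm}\label{main}
Let $\mu,\nu\in\cT(k)$ with $\mu$ nondegenerate, let $p>1$, and let $f\in\cR$ be selfadjoint and nonconstant. Put $\omega=f_*(\mu^{\boxplus p}\boxplus\nu)$. Then the following statements hold.
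\begin{enumerate}[$\quad(1)$]
\item Near every point of $\R\setminus\Sigma$, the measure $\omega$ is absolutely continuous, and its density is H\"older continuous with exponent $1/3$.
\item This density is real analytic at every point of $\R\setminus\Sigma$ where it is positive.
\item If $f$ is not composite, then $\Sigma$ is finite.
\item For every $f$, composite or not, $\omega$ has finitely many atoms and no singular continuous part. Outside a finite set, its density is locally H\"older continuous with exponent $1/3$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $L$ be the pencil of Proposition \ref{lin}. The Cauchy transform of $\omega$ is $\e^*G(z)\e$, and $\kappa(\lambda)$ is the mass at $\lambda$ of the law of $f(pX'+Y')$. Thus Theorem \ref{pencil} applies at every $\lambda\notin\Sigma$. By Stieltjes inversion, $\omega$ is absolutely continuous near $\lambda$, with density
\[x\mapsto-\frac1\pi\,\e^*\Im G(x)\,\e.\]
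This gives (1) and (2). Statement (3) follows from Theorem \ref{alg}(3).

For (4), write $f=\varphi(h)$ as in \eqref{comp}. By (1) and (3), the measure $h_*(\mu^{\boxplus p}\boxplus\nu)$ has a locally $1/3$-H\"older density $\psi$ outside a finite set $\Sigma_h$. The measure $\omega$ is its image under $\varphi$. Outside the finite set $\varphi(\Sigma_h\cup\{\varphi'=0\})$, it therefore has the density
\[x\mapsto\sum_{y\in\R:\ \varphi(y)=x}\frac{\psi(y)}{|\varphi'(y)|},\]
which is locally $1/3$-H\"older. The singular part of $\omega$ is carried by that finite set.
\end{proof}

For free convolution powers alone, no hypothesis on $\mu$ is needed.

\begin{cor}\label{powers}
For every $\mu\in\cT(k)$, every $p>1$, and every selfadjoint $f\in\cR$, the conclusions of Theorem $\ref{main}(4)$ hold for $f_*(\mu^{\boxplus p})$.
\end{cor}

\begin{proof}
After renumbering, we may assume that $1,X_1,\dots,X_l$ are linearly independent and that the other $X_j$ are real linear combinations of them. The variables $Z_j=pPX_jP$ with $j>l$ are then real affine functions of $Z_1,\dots,Z_l$. Hence $f(Z)$ is a selfadjoint polynomial in $Z_1,\dots,Z_l$. If this polynomial is constant, its law is a point mass. Otherwise we apply Theorem \ref{main} with $Y=0$.
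\end{proof}

Let $\gamma_t\in\cT(k)$ be the distribution of $k$ free centered semicircular variables of variance $t$.

\begin{cor}\label{brown}
Let $\nu\in\cT(k)$ and $t>0$, and let $f\in\cR$ be selfadjoint and nonconstant. Then $f_*(\nu\boxplus\gamma_t)$ is absolutely continuous. Near every $\lambda$ for which $\lambda-f$ is irreducible, its density is H\"older continuous with exponent $1/3$, and it is analytic wherever it is positive.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} with $\mu=\gamma_{t/2}$ and $p=2$. For every $s>0$ the distribution $\nu\boxplus\gamma_s$ has finite free Fisher information \cite{Voi98}, so $f_*(\nu\boxplus\gamma_s)$ has no atoms \cite{CS,MSW}. Taking $s=2t$ shows that no point satisfies $(b)$. Taking $s=t$ and using Theorem \ref{main}(4) gives absolute continuity.
\end{proof}

The uniformity in Theorem \ref{pencil} gives a multivariate form of the superconvergence of densities in \cite{BV}.

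\begin{thm}\label{super}
Let $f\in\cR$ be selfadjoint and not composite, and let $\mu\in\cT(k)$ be nondegenerate.
\begin{enumerate}[$\quad(1)$]
\item Let $p>1$, $\mu_m\to\mu$, and $\nu_m\to\nu$, and let $K\subset\R\setminus\Sigma$ be compact. For large $m$, the measure $f_*(\mu_m^{\boxplus p}\boxplus\nu_m)$ has a continuous density near $K$. These densities converge uniformly on $K$ to the density of $f_*(\mu^{\boxplus p}\boxplus\nu)$.
\item Suppose that $\mu$ is centered. Let $\sigma_s$ be the dilation of $\mu^{\boxplus s}$ by $s^{-1/2}$, and let $\gamma$ be the centered semicircular distribution with the covariance of $\mu$. Let $K\subset\R$ be a compact set such that $\lambda-f$ is irreducible for all $\lambda\in K$. For large $s$, the measure $f_*\sigma_s$ has a continuous density near $K$. As $s\to\infty$, these densities converge uniformly on $K$ to the density of $f_*\gamma$.
\end{enumerate}
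If $\lambda-f$ is irreducible for every real $\lambda$, then the convergence in $(2)$ is uniform on $\R$.
\end{thm}

\begin{proof}
For (1), the Cauchy transforms converge pointwise on $\C^+$, because the moments converge and the supports are bounded. By Theorem \ref{pencil}(1), for large $m$ they are uniformly H\"older continuous on a closed half-disc about any given point of $K$. They therefore converge uniformly on that half-disc. Finitely many of the diameters cover $K$.

For (2), write $\sigma_s=\mu_s^{\boxplus2}$, where $\mu_s$ is the dilation of $\mu^{\boxplus s/2}$ by $s^{-1/2}$. The free cumulants of $\mu_s$ converge to those of a nondegenerate semicircular distribution. The norms of the variables remain bounded. Indeed, a sum of $n$ free copies of a centered bounded variable has norm $O(\sqrt n)$ \cite{Voi86}, and by Proposition \ref{model} the passage from the power $\lfloor s/2\rfloor$ to the power $s/2$ at most doubles the norms. A nonconstant polynomial in a nondegenerate semicircular tuple has no atoms \cite{SS}, so no point satisfies $(b)$ for the limit. We can thus apply (1) with $p=2$ and $Y=0$. The last assertion follows because the supports lie in a fixed compact set.
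\end{proof}

We turn to Boolean powers. For a joint distribution $\sigma$ and $q>0$, the distribution $\sigma^{\uplus q}$ is obtained by multiplying the Boolean cumulants by $q$. It is the distribution of a bounded selfadjoint tuple in a $C^*$-probability space, which need not be tracial \cite{BN}.

\begin{thm}\label{boolean}
In the setting of Theorem $\ref{main}$, suppose that $f$ is not composite. Let $O$ be the open set of points of $\R\setminus\Sigma$ at which the density of $\omega$ is positive. For every $q>0$, the measure $f_*\big((\mu^{\boxplus p}\boxplus\nu)^{\uplus q}\big)$ has a positive analytic density on $O$, and its absolutely continuous part is concentrated on $O$. In particular, the support of its absolutely continuous part is $\overline O$ for every $q$.
\end{thm}

\begin{proof}
For a matrix $b$ with $\Im b>0$, let $\mathcal G_q(b)$ be the expectation of $(b-a(x))^{-1}$ under $(\mu^{\boxplus p}\boxplus\nu)^{\uplus q}$. Let $\eta$ be the generating series of the Boolean cumulants of $\mu^{\boxplus p}\boxplus\nu$. When $b^{-1}$ is small, the moment-cumulant relation reads
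\[\mathcal G_q(b)=\big(1-q\,\eta(b^{-1}a_1,\dots,b^{-1}a_k)\big)^{-1}b^{-1}.\]
Thus $\mathcal G_1=(q+(1-q)\mathcal G_1b)\,\mathcal G_q$. This identity extends analytically to all $b$ with $\Im b>0$, and by continuity to $b=A(z)$. Writing $G_q(z)$ for the value of $\mathcal G_q$ at $A(z)$, we get
\begin{equation}\label{bool}
G(z)=\big(q+(1-q)G(z)A(z)\big)G_q(z),\qquad z\in\C^+.
\end{equation}
The Cauchy transform of the measure in question is $\e^*G_q\e$.

If $x\in O$, then $G$ is analytic near $x$ and $\Im G(x)$ is negative definite. Hence $(1-q)A(x)+qG(x)^{-1}$ has positive definite imaginary part. By \eqref{bool}, $G_q$ is the inverse of $(1-q)A+qG^{-1}$ near $x$. So $G_q$ extends analytically across $x$, and $\Im G_q(x)$ is negative definite.

Now let $\lambda\notin\Sigma$, and let $\Delta$ be the half-disc of Theorem \ref{pencil}. By Lemma \ref{key} and \eqref{blocks}, $G$ is invertible on $\Delta$. By \eqref{bool}, the analytic function $\det(q+(1-q)GA)$ has no zeros in $\Delta$. It is continuous on $\overline\Delta$, so it is nonzero at almost every point $x$ of the diameter. If such a point is not in $O$, then $G(x)$ is Hermitian. The boundary value $G_q(x)=(q+(1-q)G(x)A(x))^{-1}G(x)$ is then Hermitian as well. Hence the density of the absolutely continuous part vanishes almost everywhere outside $O$.
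\end{proof}

We close with examples which show that the statement of Theorem \ref{main} cannot be improved in the obvious ways. The exponent $1/3$ is optimal already for $k=1$ and $f=x_1$, where cubic root cusps occur \cite{Biane,Mor}. In that case, take $Y=0$ and let $\alpha$ be an atom of $\mu$ of largest mass. Condition $(b)$ at $p\alpha$ becomes $\mu(\{\alpha\})\geq1-1/p$, which is the exact threshold for an atom or an unbounded density \cite{BB1,Mor}.

The points in $(a)$ must be excluded. Under $\gamma_1$, the polynomial $x_1x_2x_1$ has the compound free Poisson law with rate one and semicircular jumps \cite{NS}. Its Cauchy transform $\mathcal G$ satisfies $z\mathcal G^2=\mathcal G_{\mathrm{sc}}(1/\mathcal G)$, where $\mathcal G_{\mathrm{sc}}$ is the Cauchy transform of the standard semicircle law. This equation prevents $\mathcal G$ from having a finite limit at $0$. The density is therefore not H\"older continuous near $0$.

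Finally, the exponent $p>1$ cannot be replaced by $p=1$, even when both distributions are nondegenerate. Let $X_1$ and $Y_1$ be free nonconstant semicircular variables such that $X_1-Y_1$ has spectrum $[-1,3]$. Put $X=(X_1,-2X_1^2)$, $Y=(Y_1,-2Y_1^2)$, and $f=x_1^2+x_2$. Then $\lambda-f$ is irreducible for every $\lambda$, and
\[f(X+Y)=-(X_1-Y_1)^2\]
has no atoms. Its density is positive at $-1$, but it is not analytic there.

\end{document}
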